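\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\crl}{{\sf crl}}
\newcommand{\inj}{{\rm inj}}
\newcommand{\lcg}{{\mathcal L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\title[Cup products and pinched curvature]{Critical values of cup products
and a $1/7$-pinching theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $M$ be a compact and simply-connected manifold of even dimension $n$
with sectional curvature $1\le K\le\Delta$. We show that for short loops
a cup product in the cohomology of the loop space raises the critical
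length by a factor which depends only on $\Delta$. For $\Delta<7$ it
follows that the ring $H^*(M;\z[1/2])$ is generated by one element.
For arbitrary $\Delta$ there is a number $N$, independent of the
dimension, such that up to degree $n/N$ the rational cohomology of $M$
is a polynomial algebra on fewer than $N$ generators of even degree.

Abresch \& Meyer proved that the rational cohomology is generated by one
element for $\Delta\le 4(1+1/27000)^2$. In dimension four this was known
for $\Delta\le1+3\sqrt3$ by work of Bettiol, Kummer \& Mendes.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a compact and simply-connected Riemannian manifold of
dimension $n\ge2$ and fix $p\in M$. We write $\Omega$ for the space of
continuous loops based at $p$, and $\Lambda$ for the manifold of closed
$H^1$-curves $\gamma:[0,1]\to M$. Length and energy are
\[
L(\gamma)=\int_0^1\|\gamma'\|\,dt,\qquad
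E(\gamma)=\frac12\int_0^1\|\gamma'\|^2\,dt .
\]
Let $\lcg$ be the length of a shortest non-trivial closed geodesic.

A \emph{lasso} is a pair $(\sigma,\gamma)$ with $\gamma\in\Lambda$ and a
continuous path $\sigma$ from $p$ to $\gamma(0)$. It determines the loop
$\lambda(\sigma,\gamma)=\sigma*\gamma*\sigma^{-1}\in\Omega$.
Let $Y^{<\ell}$ be the space of lassos with $2E(\gamma)<\ell^2$; there is no
condition on $\sigma$. For a field $\F$ and a class
$\omega\in H^k(\Omega;\F)$, $k>0$, we define the \emph{critical length}
\[
\crl(\omega)=\sup\left\{\ell>0\,;\ \lambda^*\omega
\text{ vanishes on }Y^{<\ell}\right\}\in(0,\infty].
\]
One always has $\crl(\omega)\ge\lcg$. If the sectional curvature satisfies
$K\ge1$, then every non-zero class of degree $k\le n-2$ has
$\crl(\omega)\le\pi$. The homological form of this bound is used by
Rademacher~\cite{Ra} to show that $M$ is homeomorphic to a sphere if the
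critical length of the lowest homology of loops exceeds $\pi$.
We combine the bound with a lower estimate for the critical length of a
product. This gives information about manifolds which are not spheres:

\begin{theorem}\label{thm:one}
Let $M$ be a compact and simply-connected Riemannian manifold of even
dimension $n$.

\smallskip
(a) If $1\le K<7$, then for some $m\ge1$ and a class $x$ of even degree $n/m$
\[
H^*(M;\z[1/2])\cong\z[1/2][x]/(x^{m+1}).
\]
In particular $M$ has positive Euler characteristic and is not a product.
If $n=4$, then $M$ is homeomorphic to $S^4$ or $\mathbb{CP}^2$.

\smallskip
(b) For every $\Delta\ge1$ there is a number $N=N(\Delta)$, independent of
$n$, with the following property. If $1\le K\le\Delta$, then in degrees
$\le n/N$ the ring $H^*(M;\Q)$ agrees with a polynomial algebra on fewer
than $N$ generators of even degree. In particular $b_i(M)=0$ for all odd
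$i\le n/N$.
\end{theorem}

\begin{remark}
(a) For $1\le K\le4$ the manifold is a sphere or a projective space by the
theorems of Berger and Klingenberg, cf.~\cite{CE}, and by
Brendle \& Schoen~\cite{BS} for the differentiable statement.
Berger~\cite{Be} and Petersen \& Tao~\cite{PT} extended the classification
to $1\le K\le4+\epsilon(n)$ by compactness arguments.
Abresch \& Meyer~\cite{AM} found an explicit constant: in even dimensions
the cohomology with coefficients $\Q$ or $\z_2$ is generated by one element
if $1\le K\le4(1+1/27000)^2\approx4.0003$. In dimension four the conclusion of
Part~(a) is due to Bettiol, Kummer \& Mendes~\cite{BKM} for
$1\le K\le1+3\sqrt3\approx6.196$. These are the best earlier constants known to us.

(b) Part~(a) needs an upper curvature bound. The flag manifold $SU(3)/T^2$
carries a metric with $1\le K\le64$, cf.~\cite{Va}. Metrics of positive
curvature on $S^2\times S^2$ and $S^3\times S^3$ were recently constructed by
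Brendle \& Hung~\cite{BH} and by Guo, Fang \& Lu~\cite{GFL}. By Part~(a),
every positively curved metric on these two manifolds has
$\max K\ge7\min K$.

(c) The estimates of Berger \& Bott~\cite{BB} and Gromov~\cite{Gr} for Betti
numbers depend on the dimension. Part~(b) bounds $b_i(M)$ in terms of $i$
and $\Delta$ for $n\ge iN$. Applying~\cite{Gr} in the remaining dimensions,
we get $b_i(M)\le C(i,\Delta)$ for all even $n$. Our $N$ is explicit, with
$\log N=O(\Delta\log\Delta)$.
\end{remark}

Both parts follow from one inequality. Put
\begin{equation}\label{eq:q}
q=q(\Delta)=\frac{\sqrt7}{2}\ \text{ for }\Delta\le7,\qquad
q=q(\Delta)=\sqrt{\frac{\Delta+3}{\Delta+1}}\ \text{ for }\Delta>7 .
\end{equation}

\begin{theorem}\label{thm:two}
Let $M$ be compact, simply-connected and of even dimension, with
$1\le K\le\Delta$. Let $\F$ be a field of characteristic $\ne2$. Then
any two classes $\omega_1,\omega_2\in H^*(\Omega;\F)$ of positive degree satisfy
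\[
\crl(\omega_1\cup\omega_2)\ \ge\ q\cdot\min\{\crl(\omega_1),\crl(\omega_2),\pi\}.
\]
\end{theorem}

Since $q>1$ for every $\Delta$, we also obtain a statement without an upper
curvature bound. It concerns the borderline case of the sphere theorem
in~\cite{Ra}.

\begin{corollary}\label{cor:pi}
Let $M$ be compact, simply-connected and of even dimension. If $K\ge1$ and
$\lcg\ge\pi$, then the conclusion of Theorem~\ref{thm:one}(a) holds.
\end{corollary}

Theorem~\ref{thm:two} is a version for families of the argument of
Synge~\cite{Sy}, who shortens a closed geodesic by moving it along a closed
parallel normal field. For an arbitrary loop we replace this field by a fixed
point, called a \emph{pole}, of the rotation obtained by rolling $M$ along the loop on the unit
sphere. In even dimensions the poles form an even-dimensional sphere.
Hence we can pass from loops to pairs (loop, pole) without losing cohomology,
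as long as $2$ is invertible. For each pair of opposite poles, at least one
can be used to shorten the loop by the factor $q$. This gives a covering by two
sets, and one factor of the cup product vanishes on each of them.

A different argument, with three paths instead of one loop, works for all
coefficients and in all dimensions. Let $\inj$ be the injectivity radius of $M$.

\begin{theorem}\label{thm:three}
Let $M^n$ be compact and simply-connected with $K\ge1$ and
$\inj\ge\pi/\sqrt6$. Then $M$ is $\lfloor n/4\rfloor$-connected, or it has
the integral cohomology ring of $\mathbb{CP}^{n/2}$ or $\mathbb{HP}^{n/4}$.
\end{theorem}

\begin{remark}
(a) Klingenberg's estimate, cf.~\cite[ch.~5]{CE}, says that a compact and
simply-connected manifold of even dimension with $0<K\le\Delta$ satisfies
\begin{equation}\label{eq:kling}
\lcg\ge2\,\inj\ge2\pi/\sqrt\Delta .
\end{equation}
So Theorem~\ref{thm:three} applies if $n$ is even and $1\le K\le6$. If in
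addition $n\ge8$ and $\pi_2(M)\ne0$, then $M$ is homotopy equivalent to
$\mathbb{CP}^{n/2}$.

(b) Theorem~\ref{thm:two} is false in odd dimensions. On the round $3$-sphere
of curvature $7$, the rational class $\omega$ of degree two and its square both
have critical length $2\pi/\sqrt7$. We do not know whether
Theorem~\ref{thm:one} has an analogue in odd dimensions, whether
$2$-torsion can occur in Part~(a), or what the best constant in Part~(a) is.
\end{remark}

\section{A Rauch type comparison result}

In this section $1\le K\le\Delta$. We put
\[
\kappa=\max\left\{2,\sqrt{(1+\Delta)/2}\right\},\qquad u=\sqrt{q^2-1}.
\]
Thus $(\kappa,u)=(2,\sqrt3/2)$ for $\Delta\le7$, and $u=1/\kappa$ for
$\Delta>7$. In both cases $0<u<1$ and $|K-\kappa^2|\le\kappa^2-1$.

The second Rauch theorem, which is the tool in~\cite{Ra}, applies only up to
the first focal point. We need an estimate which can go further. It is
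obtained by comparison with the mean of the two curvature bounds, a method
due to Karcher~\cite[App.~A]{Ka}.

\begin{proposition}\label{pro:jacobi}
Let $J$ be a normal Jacobi field along a unit speed geodesic with
$J'(0)=-bJ(0)$, $b\in\R$. Put $\phi_\nu(s)=\cos\nu s-(b/\nu)\sin\nu s$.
If $\phi_\kappa\ge0$ on $[0,\rho]$, then
$\|J(\rho)\|\le\phi_1(\rho)\|J(0)\|$.
\end{proposition}

\begin{proof}
Since $\phi_\kappa(\pi/\kappa)=-1$ we have $\kappa\rho<\pi$. So the kernel
$G(s,\tau)=\kappa^{-1}\sin\kappa(s-\tau)$ is non-negative for
$0\le\tau\le s\le\rho$. In a parallel normal frame $J''+RJ=0$, where $R$ is
symmetric and $\|\kappa^2-R\|\le\kappa^2-1$. Variation of constants gives
\begin{align*}
J(s)&=\phi_\kappa(s)J(0)+\int_0^sG(s,\tau)\,(\kappa^2-R(\tau))J(\tau)\,d\tau,\\
\phi_1(s)&=\phi_\kappa(s)+(\kappa^2-1)\int_0^sG(s,\tau)\,\phi_1(\tau)\,d\tau .
\end{align*}
As $\phi_\kappa\ge0$, the function $\psi=\|J\|-\phi_1\|J(0)\|$ satisfies
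$\psi(s)\le(\kappa^2-1)\int_0^sG(s,\tau)\psi(\tau)\,d\tau$ on $[0,\rho]$.
Gronwall's inequality for $\max\{\psi,0\}$ shows $\psi\le0$.
\end{proof}

For $z^2+v^2=1$ with $v\ge0$, we define $h>0$ and $\rho\in[0,\pi/2)$ by
\begin{equation}\label{eq:hrho}
he^{i\rho}=1+uz+iuv,\qquad\text{so that}\quad h^2=q^2+2uz .
\end{equation}

\begin{lemma}\label{lem:admissible}
If $v>0$ and $b=z/v$, then $\phi_\kappa\ge0$ on $[0,\rho]$, and
$\phi_1(\rho)=1/h$.
\end{lemma}

\begin{proof}
Equation~\eqref{eq:hrho} gives $\phi_1(\rho)=(1+uz)/h-uz/h=1/h$.

Let $\Delta\le7$. Then $\phi_2(s)=\cos^2s\,(1-b\tan s-\tan^2s)$. The concave
function $1-b\tau-\tau^2$ equals $1$ at $\tau=0$. At
$\tau=\tan\rho=uv/(1+uz)$ it equals
\[
\frac{1+uz-u^2(1-z^2)}{(1+uz)^2}=\frac{(uz+1/2)^2}{(1+uz)^2}\ge0,
\]
where we used $u^2=3/4$. Hence it is non-negative in between.

Let $\Delta>7$. From $h^2=(u+z)^2+v^2$ we get $\sin\rho\le u=1/\kappa$, so
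$\kappa\rho\le\pi/2$. It therefore suffices to show
$\kappa\cot\kappa\rho\ge b$. We have $\cot\rho=b+1/(uv)\ge b+\kappa$, and
$y\cot y\ge\cos y\ge1-y^2/2$ for $0<y\le\pi/2$. Thus
\[
\kappa\cot\kappa\rho\ge\frac1\rho-\frac{\kappa^2\rho}2
\ge\cot\rho-\frac\pi4\kappa\ge b .\qedhere
\]
\end{proof}

For $\gamma\in\Lambda$ we consider the following linear system for a function $z$
and a vector field $V$ along $\gamma$:
\begin{equation}\label{eq:cartan}
z'=\langle V,\gamma'\rangle,\qquad \frac{\nabla V}{dt}=-z\,\gamma' .
\end{equation}
This is parallel transport for the Cartan connection modelled on the unit
sphere. If $M$ is the unit sphere, the solutions are the normal and tangential
parts of constant vectors in $\R^{n+1}$. In general $z^2+\|V\|^2$ is constant, so
\[
A_\gamma:(z(0),V(0))\longmapsto(z(1),V(1))
\]
is an orthogonal transformation of $\R\oplus T_{\gamma(0)}M$. The solutions
depend continuously on $\gamma\in\Lambda$ and on the initial value, uniformly
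in $t$. Since $\Lambda$ is connected and $A_\gamma$ is the identity for a point
curve, $\det A_\gamma=1$.

\begin{definition}\label{def:pole}
A \emph{pole} of $\gamma$ is a unit vector $Z$ with $A_\gamma Z=Z$. We identify
it with the corresponding periodic solution $(z,V)$ of~\eqref{eq:cartan}.
Define $h(t)$ and $\rho(t)$ by~\eqref{eq:hrho} with $v=\|V\|$, and put
\[
W=\rho\,\frac V{\|V\|},\qquad \gamma_Z(t)=\exp_{\gamma(t)}W(t),
\]
with $W=0$ where $V=0$.
\end{definition}

Since $\rho=\arctan\left(u\|V\|/(1+uz)\right)$, the vector $W$ is a smooth
function of $(z,V)$. So $\gamma_Z$ is a closed $H^1$-curve, and it depends
continuously on $(\gamma,Z)$ in the $C^0$-topology. On the unit sphere it is the
radial projection of the translated curve $\gamma+uZ$.

\begin{proposition}\label{pro:short}
If $Z=(z,V)$ is a pole of $\gamma$ with $\int_0^1z\,dt\ge0$, then
\[
q\cdot\min\{L(\gamma_Z),\pi\}\le\sqrt{2E(\gamma)} .
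\]
\end{proposition}

\begin{proof}
We first show that almost everywhere
\begin{equation}\label{eq:pointwise}
h^2\|\gamma_Z'\|^2+(h')^2\le\|\gamma'\|^2 .
\end{equation}
At almost every point of the set $\{V=0\}$ we have $\nabla V/dt=0$ and
$z=\pm1$. There $\gamma'=0$ and $z'=0$, so both sides vanish.

On the open set $\{V\ne0\}$ write $z=\sin\beta$ and $V=\cos\beta\cdot U$, with
$|\beta|<\pi/2$ and $\|U\|=1$. Let $T$ be the component of $\gamma'$
orthogonal to $U$. Then~\eqref{eq:cartan} becomes
\[
\gamma'=\beta'U+T,\qquad \frac{\nabla U}{dt}=-\tan\beta\cdot T .
\]
For fixed $t$ let $c(s)=\exp_{\gamma(t)}(sU(t))$. Let $J$ be the normal Jacobi
field along $c$ with $J(0)=T$ and $J'(0)=-\tan\beta\cdot T$. Differentiating
$\gamma_Z=\exp_\gamma(\rho U)$ we obtain
\[
\gamma_Z'=(\beta'+\rho')\,c'(\rho)+J(\rho).
\]
Proposition~\ref{pro:jacobi} and Lemma~\ref{lem:admissible} give
$h\|J(\rho)\|\le\|T\|$. Equation~\eqref{eq:hrho} is equivalent to
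$he^{i(\beta+\rho)}=e^{i\beta}+iu$, and the derivative of this identity gives
$(h')^2+h^2(\beta'+\rho')^2=(\beta')^2$. Together these
prove~\eqref{eq:pointwise}.

We may assume $L(\gamma_Z)>0$. Let $\vartheta=\min\{L(\gamma_Z),\pi\}$ and
\[
\theta(t)=\frac{\vartheta}{L(\gamma_Z)}\int_0^t\|\gamma_Z'\|\,d\tau,
\qquad w(t)=h(t)e^{i\theta(t)} .
\]
Then $|w'|\le\|\gamma'\|$ by~\eqref{eq:pointwise}, and
$w(1)=e^{i\vartheta}w(0)$. Expand
$w=\sum_{j\in\z}c_je^{i(\vartheta+2\pi j)t}$. Since $0\le\vartheta\le\pi$, we have
$|\vartheta+2\pi j|\ge\vartheta$ for all $j$. Therefore
\[
2E(\gamma)\ge\int_0^1|w'|^2\,dt\ge\vartheta^2\int_0^1h^2\,dt
=\vartheta^2\Big(q^2+2u\int_0^1z\,dt\Big)\ge\vartheta^2q^2 .\qedhere
\]
\end{proof}

\section{Morse theory on path spaces}

We use Alexander--Spanier cohomology, because the space of poles of a family of loops need not
be locally contractible. On finite complexes, on $\Omega$ and on $Y^{<\ell}$ it agrees with singular
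cohomology, cf.~\cite[ch.~6]{Sp}. With field coefficients, a singular class
vanishes if its pull-back to every finite complex vanishes. We also use the
following standard fact. Let a compact metric space be the union of closed sets
$X_1,\dots,X_r$, and let the class $\eta_j$ vanish on $X_j$. Then $\eta_j$
vanishes on a neighbourhood of $X_j$, and hence
$\eta_1\cup\dots\cup\eta_r=0$.

\begin{lemma}\label{lem:speed}
Let $\gamma_y:[0,1]\to M$ be a $C^0$-continuous family of curves, parametrized
by a compact space, with $\sup_yL(\gamma_y)<\ell$. Then it is homotopic, with
fixed end points, to an $H^1$-continuous family of curves of speed less than
$\ell$.
\end{lemma}

\begin{proof}
For large $m$ the family is homotopic to the family of geodesic polygons with
vertices $\gamma_y(j/m)$. Let $d_1,\dots,d_m$ be the side lengths. Traverse
the $j$-th side with constant speed in a time proportional to $d_j+\epsilon$.
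The speed is at most $L(\gamma_y)+m\epsilon$, and we choose $\epsilon>0$ small.
\end{proof}

\begin{lemma}\label{lem:crl}
Let $\omega\in H^k(\Omega;\F)$ with $k>0$, where $\F$ is any field.

\smallskip
(a) Let $X$ be a compact metric space. Let $f:X\to\Omega$ be homotopic to
$y\mapsto\sigma_y*\gamma_y*\sigma_y^{-1}$, for $C^0$-continuous families of
paths $\sigma_y$ and closed curves $\gamma_y$. If
$\sup_yL(\gamma_y)<\crl(\omega)$, then $f^*\omega=0$.

\smallskip
(b) $\crl(\omega)\ge\lcg$.

\smallskip
(c) If $K\ge1$, $k\le n-2$ and $\omega\ne0$, then $\crl(\omega)\le\pi$.
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:speed}, the map $f$ factors up to homotopy through
$Y^{<\ell}$ for some $\ell<\crl(\omega)$.

(b) Let $\ell<\lcg$. By the Palais--Smale condition, the negative gradient flow
of $E$ deforms $\{2E<\ell^2\}\subset\Lambda$ in finite time into the set of
curves of length less than $\inj$, cf.~\cite[ch.~1.4]{Kl}. These curves contract
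canonically to their initial points. During the deformation we extend $\sigma$
by the track of $\gamma(0)$. So $\lambda|Y^{<\ell}$ is homotopic to a map with
values of the form $\sigma*\sigma^{-1}$, which is null-homotopic.

(c) This is the argument of~\cite[Lemma~2(b)]{Ra}. Choose $p'$ at distance less
than $\epsilon$ from $p$ and not conjugate to $p$ along any geodesic. A geodesic
from $p$ to $p'$ of length $>\pi$ has index $\ge n-1$. By Morse
theory~\cite[\S17]{Mi}, every homology class of degree $\le n-2$ of the space of
paths from $p$ to $p'$ is represented by paths of length $\le\pi+\epsilon$.
Hence $\omega$ is non-zero on a cycle of loops of length $\le\pi+2\epsilon$.
Now apply Part~(a) and let $\epsilon\to0$.
\end{proof}

The next lemma is needed only for Theorem~\ref{thm:three}. Let $\mathcal T$ be
the space of triples $(\alpha_1,\alpha_2,\alpha_3)$ of $H^1$-paths which start
at $p$ and have a common end point.

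\begin{lemma}\label{lem:tripod}
Let $K\ge1$ and $\ell>\pi/2$. Every homology class of $\mathcal T$ of degree
$\le n-3$ is represented by triples of paths of length less than $\ell$.
\end{lemma}

\begin{proof}
Choose a smooth unbounded function $\chi:[0,\infty)\to[0,\infty)$ which vanishes on
$[0,\pi^2/8]$ and has $\chi'>0$ on $(\pi^2/8,\infty)$. Put
$\Phi=\sum_j\chi(E(\alpha_j))$. A given cycle lies in some set $\{\Phi<c\}$. As
in~\cite[\S16]{Mi}, we replace each path by a broken geodesic for a fine fixed
subdivision of $[0,1]$. This increases none of the three energies. It deforms
$\{\Phi<c\}$ onto a finite-dimensional manifold $B$, on which $\Phi$ is smooth
and the sets $\{\Phi\le c'\}$, $c'<c$, are compact.

Consider a critical point of $\Phi|B$ with $\Phi>0$, and call $\alpha_j$
\emph{active} if $E(\alpha_j)>\pi^2/8$. By the first variation formula, the active
paths are unbroken geodesics of length $>\pi/2$, and
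$\sum_j\chi'(E(\alpha_j))\,\alpha_j'(1)=0$. So their final velocities span a
space of dimension at most two.

Let $w\ne0$ be orthogonal to this space, and let $W_j$ be the parallel field
along $\alpha_j$ with $W_j(1)=w$. We vary each path by
$\exp_{\alpha_j(t)}\left(s\sin(\pi t/2)W_j(t)\right)$. For an active path the first
variation of the energy vanishes, and the second variation is at most
\[
\tfrac12\left(\pi^2/4-L(\alpha_j)^2\right)\|w\|^2<0 .
\]
The other paths contribute $o(s^2)$ to $\Phi$. Passing to broken geodesics gives
a curve in $B$ along which $\Phi$ is no larger, and whose initial velocity depends linearly
and injectively on $w$. Hence the critical point has index $\ge n-2$.

For regular values $0<\eta<c'<c$ we approximate $\Phi$ between these levels by a Morse function,
as in~\cite[\S22]{Mi}. This shows that $\{\Phi\le c'\}$ arises from
$\{\Phi\le\eta\}$, up to homotopy, by attaching cells of dimension $\ge n-2$. For
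small $\eta$, all paths in $\{\Phi\le\eta\}$ are shorter than $\ell$.
\end{proof}

\section{Critical values of cup products}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $\ell_0=\min\{\crl(\omega_1),\crl(\omega_2),\pi\}$ and $\ell<q\ell_0$. Let
$y\mapsto(\sigma_y,\gamma_y)$ be a map from a finite complex $X$ to $Y^{<\ell}$,
and let $f:X\to\Omega$ be its composition with $\lambda$. We have to show that
$f^*(\omega_1\cup\omega_2)=0$. Consider
\[
\widetilde X=\left\{(y,Z)\,;\ y\in X,\ Z\text{ is a pole of }\gamma_y\right\}.
\]
This is a closed subset of a sphere bundle over $X$, hence a compact metric
space. Let ${\rm pr}:\widetilde X\to X$ be the projection.

We claim that ${\rm pr}^*$ is injective. The transformation $A_{\gamma_y}$ is a
rotation of a space of odd dimension $n+1$. Its non-real eigenvalues come in
pairs, and the eigenvalue $-1$ has even multiplicity. So its fixed space has odd
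dimension. Hence the map $\widetilde X/\{\pm1\}\to X$ is surjective, and its
fibres are real projective spaces of even dimension. These have the
$\F$-cohomology of a point. By the Vietoris--Begle
theorem~\cite[Thm.~6.9.15]{Sp}, this map induces an isomorphism in cohomology.
The double covering $\widetilde X\to\widetilde X/\{\pm1\}$ induces an injection,
by the transfer~\cite[Thm.~III.7.2]{Br}. This proves the claim.

Now $\widetilde X$ is the union of the closed sets
\[
X_1=\Big\{\int_0^1z\,dt\ge0\Big\},\qquad X_2=\Big\{\int_0^1z\,dt\le0\Big\}.
\]
On $X_1$ we deform $\gamma=\gamma_y$ through the closed curves
$\exp_\gamma(sW)$, $0\le s\le1$, into $\gamma_Z$. At the same time we extend
$\sigma_y$ by the track of the initial point. Since
$\sqrt{2E(\gamma)}<\ell<q\pi$, Proposition~\ref{pro:short} gives
\[
L(\gamma_Z)\le\ell/q<\crl(\omega_1).
\]
By Lemma~\ref{lem:crl}(a), the class ${\rm pr}^*f^*\omega_1$ vanishes on $X_1$.
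On $X_2$ we use the pole $-Z$ in the same way, and find that
${\rm pr}^*f^*\omega_2$ vanishes on $X_2$. Hence
${\rm pr}^*f^*(\omega_1\cup\omega_2)=0$, and the claim completes the proof.
\end{proof}

Next we translate the vanishing of products in $H^*(\Omega)$ into a statement
about $M$. Let $\F$ be any field. Let $a\ge2$ be the least positive degree with
$H^a(M;\F)\ne0$, and choose $0\ne x\in H^a(M;\F)$. In the Serre spectral sequence
of the path fibration we have $H^j(\Omega;\F)=0$ for $0<j<a-1$, and there is a
class $\xi\in H^{a-1}(\Omega;\F)$ with $d_a\xi=x$. Let
$\mu:\Omega\times\Omega\to\Omega$ be the composition of loops.

\begin{lemma}\label{lem:serre}
Let $d\ge a$, and assume that $\xi\cup\omega=0$ for all classes $\omega$ with
$0<\deg\omega<d$. Then in degrees $\le d$ the cohomology $H^*(M;\F)$ is spanned
by powers of $x$. If $d\ge2a$, then $x^2\ne0$.
\end{lemma}

\begin{proof}
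The assumption includes $\xi^2=0$. Suppose that there is a class
$\eta\notin\F\xi$ with $0<\deg\eta<d$, and choose one of least degree. Then for
some $c\in\F$
\[
\mu^*\xi=\xi\otimes1+1\otimes\xi,\qquad
\mu^*\eta=\eta\otimes1+1\otimes\eta+c\,\xi\otimes\xi .
\]
Using $\xi^2=\xi\eta=0$ we obtain
$0=\mu^*(\xi\eta)=\xi\otimes\eta\pm\eta\otimes\xi$. This contradicts the linear
independence of $\xi$ and $\eta$. So the only non-zero rows of index $<d$ in the
spectral sequence are those of $1$ and $\xi$.

Every class in $H^j(M;\F)$ with $0<j\le d$ is hit by a differential, which starts
in a row of index $<d$. Hence the class has the form $d_a(y\otimes\xi)=\pm yx$.
The first statement follows by induction on $j$.

If $x^2=0$, then $x\otimes\xi$ is a permanent cycle. It can only be hit from the
rows $a,\dots,2a-2$. These vanish if $d\ge2a$, which is a contradiction.
\end{proof}

\section{Proof of Theorem 1}

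(a) We prove Corollary~\ref{cor:pi} at the same time. If $1\le K<7$, then
$\max K<7$ by compactness. So $q=\sqrt7/2$, and $\lcg>2\pi/\sqrt7$
by~\eqref{eq:kling}. In the case of Corollary~\ref{cor:pi} we take
$\Delta=\max K$ and use $q>1$. In both cases
\[
q\cdot\min\{\lcg,\pi\}>\pi .
\]
Let $\F$ have characteristic $\ne2$. By Theorem~\ref{thm:two} and
Lemma~\ref{lem:crl}(b), any product of two classes of positive degree in
$H^*(\Omega;\F)$ has critical length $>\pi$. By Lemma~\ref{lem:crl}(c), such a
product vanishes if its degree is at most $n-2$.

We show that $x$ generates $H^*(M;\F)$. This is clear if $a=n$. Otherwise
$a\le n/2$ by Poincar\'e duality. For $\deg\omega<n-a$ the product
$\xi\cup\omega$ has degree $\le n-2$, so Lemma~\ref{lem:serre} applies with
$d=n-a$. Thus the powers of $x$ span the cohomology up to degree $n-a$. By
duality, $H^j(M;\F)=0$ for $n-a<j<n$ and $H^n(M;\F)=x\cup H^{n-a}(M;\F)$. Hence
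$x$ generates.

The degree $a$ is even, since otherwise $x^2=0$ and $n=a$ would be odd. So for
every odd prime $s$ the $\z_s$-cohomology is concentrated in even degrees, and
$H^*(M;\z[1/2])$ is free. A generator of its lowest non-zero group of positive degree
reduces to an algebra generator modulo every odd prime. Therefore its powers
form a basis. If $n=4$, we get $b_2(M)\le1$, and Freedman's
classification~\cite{Fr} shows that $M$ is homeomorphic to $S^4$ or
$\mathbb{CP}^2$.

\smallskip
(b) Let $j\ge1$ be the least integer with $q^j>\sqrt\Delta/2$, and put $N=2^j$.
By Theorem~\ref{thm:two}, Lemma~\ref{lem:crl}(b) and induction on $i\ge1$, a
product of $2^i$ classes of positive degree in $H^*(\Omega;\Q)$ has critical
length at least $\min\{q^i\lcg,q\pi\}$. For $i=j$ this exceeds $\pi$,
by~\eqref{eq:kling}. So by Lemma~\ref{lem:crl}(c), every product of $N$ such
classes vanishes if its degree is at most $n-2$.

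The ring $H^*(\Omega;\Q)$ is a free graded commutative algebra with
$\dim\pi_i(M)\otimes\Q$ generators in degree $i-1$, cf.~\cite[\S16]{FHT}. A
product of $N$ generators with $i\le n/N$ has degree at most $n-N\le n-2$, so it
vanishes. But the $N$-th power of a generator of even degree is non-zero, and so
is the product of $N$ distinct generators. Hence $\pi_i(M)\otimes\Q=0$ for odd
$i\le n/N$, and
\[
\sum_{i\le n/N}\dim\pi_i(M)\otimes\Q<N .
\]
Thus the minimal model of $M$ has fewer than $N$ generators of degree $\le n/N$,
and all of them have even degree. The differential of such a generator is a
decomposable element of odd degree. It is therefore a polynomial of odd degree in
generators of even degree, and so it is zero. Consequently the minimal model coincides with
$H^*(M;\Q)$ in degrees $\le n/N$. \qed

\section{Triple products and integer coefficients}

In this section $n$ and the field $\F$ are arbitrary.

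\begin{proposition}\label{pro:triple}
Let $K\ge1$ and $\inj\ge\pi/\sqrt6$. If
$\omega_1,\omega_2,\omega_3\in H^*(\Omega;\F)$ have positive degrees with sum at
most $n-3$, then $(\omega_1\otimes\omega_2)\cup\mu^*\omega_3=0$ in
$H^*(\Omega\times\Omega;\F)$.
\end{proposition}

\begin{proof}
Define $f_{jl}:\mathcal T\to\Omega$ by $f_{jl}=\alpha_j*\alpha_l^{-1}$.
Contracting $\alpha_2$ shows that
$(f_{12},f_{23}):\mathcal T\to\Omega\times\Omega$ is a homotopy equivalence, and
$f_{13}\simeq\mu\circ(f_{12},f_{23})$. So we have to show that
\[
f_{12}^*\omega_1\cup f_{23}^*\omega_2\cup f_{13}^*\omega_3=0 .
\]

For $0<r<\pi/2$ put $\delta(r)=\arccos\left(1-\frac32\sin^2r\right)$. For
$r_0=\pi/\sqrt6$ we have $\sin^2r_0=0.9191\ldots$, and
\[
(\pi-2r_0)+\delta(r_0)<0.577+1.960<2.565<2r_0\le\lcg .
\]
Hence we can fix $r<r_0$ and $\ell>\pi/2$ with
\begin{equation}\label{eq:numbers}
2(\ell-r)+\delta(r)<\lcg .
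\end{equation}
By Lemmas~\ref{lem:tripod} and~\ref{lem:speed}, it suffices to show that the
product vanishes on every finite complex $X$ of triples whose paths have speed
less than $\ell$.

Let $t_0=r/\ell$. The arcs $\alpha_j|[0,t_0]$ lie in the closed ball $D$ of
radius $r<\inj$ about $p$. Using normal coordinates, we identify $D$ with a
convex cap of radius $r$ in the unit sphere. By Rauch's theorem, the length of a
curve in $D$ is at most its spherical length. Let $p_j=\alpha_j(t_0)\in D$.

Among three vectors in $T_pM$ there are two which form an angle $\le2\pi/3$, or
one of them is zero. By the spherical law of cosines, the corresponding points
$p_j,p_l$ have a spherical distance whose cosine is at least
$\cos^2r-\frac12\sin^2r$. So $X$ is the union of the three closed sets $X_{jl}$,
$j<l$, on which this distance is at most $\delta(r)$.

On $X_{jl}$, let $\gamma$ be the closed curve which follows $\alpha_j$ from $p_j$
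to the common end point, then $\alpha_l$ backwards to $p_l$, and then the
spherical segment from $p_l$ to $p_j$. It depends continuously on the triple.
Since $D$ is contractible, $f_{jl}|X_{jl}$ is homotopic to
$\sigma*\gamma*\sigma^{-1}$ with $\sigma=\alpha_j|[0,t_0]$. Moreover
$L(\gamma)\le2(\ell-r)+\delta(r)$. By~\eqref{eq:numbers} and
Lemma~\ref{lem:crl}(a),(b), the map $f_{jl}|X_{jl}$ is zero on cohomology of
positive degree. Hence the product vanishes on $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Assume that $M$ is not $\lfloor n/4\rfloor$-connected. Then for some $a$ with
$2\le a\le n/4$, the manifold is $(a-1)$-connected and $H_a(M;\z)\ne0$. Let $s$
be a prime with $H^a(M;\z_s)\ne0$. Take $\F=\z_s$, and let $x$ and $\xi$ be as in
Lemma~\ref{lem:serre}.

For $0<\deg\omega<n-2a$, Proposition~\ref{pro:triple} gives
$(\xi\otimes\xi)\cup\mu^*\omega=0$. The component of this class whose second
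factor has degree $a-1$ is $\pm(\xi\cup\omega)\otimes\xi$. So $\xi\cup\omega=0$,
and Lemma~\ref{lem:serre} applies with $d=n-2a\ge\max\{2a,n/2\}$. Thus $x^2\ne0$,
and the powers of $x$ span the cohomology up to degree $n-2a$. By Poincar\'e
duality, $x^2$ pairs non-trivially with one of these powers. Hence $a$ divides
$n$, and $x^{n/a}\ne0$. Duality also determines the Betti numbers above degree
$n/2$, and we obtain
\begin{equation}\label{eq:trunc}
H^*(M;\z_s)\cong\z_s[x]/(x^{n/a+1}).
\end{equation}

In particular $H^{a+1}(M;\z_s)=0$. So $H_a(M;\z)$ has no $s$-torsion and
therefore has positive rank. Then $H^a(M;\z_s)\ne0$ for every prime $s$, and
\eqref{eq:trunc} holds for every prime. It follows that
$H^*(M;\z)\cong\z[x]/(x^{n/a+1})$. Since $x^3\ne0$, the degree $a$ equals $2$ or
$4$ by~\cite[Cor.~4L.10]{Ha}.
\end{proof}

\end{document}
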